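\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\les}{\lesssim}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\bn}{\bar\nabla}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\sv}{\mathbf s}
\newcommand{\nn}[1]{\Vert #1\Vert}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Free boundary Euler equations with H\"older vorticity]{Local well-posedness for the incompressible free boundary Euler equations with surface tension and H\"older continuous vorticity}
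\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motion of a three-dimensional drop of an ideal liquid with surface tension is locally well-posed for velocities in $C^{1,\al}$, with $\al>0$ arbitrarily small. The free surface is taken in $H^{3.5+\delta}$ and its normal velocity in $H^{2+\delta}$, where $\al<\delta<0.5$, and both keep their regularity. No derivative of the vorticity is required. This extends the theory of Lichtenstein and G\"unther to a capillary free boundary.
\end{abstract}

\maketitle

\section{Introduction}

We study a drop of an ideal incompressible liquid which occupies a moving bounded domain $\Om(t)\subset\mathbb R^3$ with boundary $\Ga(t)$. The velocity $u$ and the pressure $p$ satisfy
\begin{align}
&\pa_t u+u\cdot\nabla u+\nabla p=0 \quad\text{in }\Om(t), \label{E1}\\
&\dive u=0 \quad\text{in }\Om(t), \label{E2}\\
&p=\sigma\kappa \quad\text{on }\Ga(t), \label{E3}\\
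&\Ga(t)\text{ moves with the normal velocity }u\cdot n. \label{E4}
\end{align}
Here $n$ is the outward unit normal, $\kappa$ is the sum of the principal curvatures, and $\sigma>0$ is the coefficient of surface tension. The domain $\Om(0)$ and the velocity $u(0)=u_0$ are prescribed. The purpose of this paper is to solve \eqref{E1}--\eqref{E4} locally in time when the vorticity $\omega=\curl u$ is only H\"older continuous.

In the whole space and in rigid containers, H\"older classes are the original setting of the local theory, which goes back to Lichtenstein \cite{Li} and G\"unther \cite{Gu}. In the whole space, the equations are well-posed in $C^{1,\al}$ for $0<\al<1$ and ill-posed in $C^1$ \cite{BL,EM}, and $C^{1,\al}$ is the class in which Elgindi \cite{El} constructed a singularity. The theory extends to a fluid coupled with a rigid body \cite{GST}. A free surface brings a new obstacle. It carries dispersive waves, and the capillary group $e^{it|D|^{3/2}}$ is unbounded on H\"older spaces. The surface must therefore be estimated in $L^2$ based spaces, although the flow which drives it has few derivatives in $L^2$.

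For $\sigma=0$, under the Taylor sign condition, rotational solutions were constructed by Lindblad \cite{Lin} and by Coutand and Shkoller \cite{CS}. The regularity of the velocity was lowered to $H^{2.5+\delta}$ by Wang, Zhang, Zhao, and Zheng \cite{WZZZ}, and Hadamard well-posedness in this range is due to Ifrim, Pineau, Tataru, and Taylor \cite{IPTT}. See also \cite{AKOT} for a Lagrangian construction.

For $\sigma>0$, Alazard, Burq, and Zuily \cite{ABZ} solved the irrotational problem for surfaces in $H^{3.5+\delta}$, and de~Poyferr\'e and Nguyen \cite{PN} went below this level by means of Strichartz estimates. Rotational solutions were obtained by Schweizer \cite{Sc}, by Coutand and Shkoller \cite{CS}, and, for velocities in $H^3$, by Shatah and Zeng \cite{SZ1,SZ2}. The work closest to ours is that of Disconzi, Kukavica, and Tuffaha \cite{DKT}. They proved a~priori estimates for velocities in $H^{2.5+\delta}$ whose initial normal trace is in $H^{2.5}$. Continuation criteria were found by Julin and La~Manna \cite{JL} and by Hao, Luo, and Yang \cite{HLY}. For recent results on conducting and compressible liquids, see \cite{LY,LZ}. To our knowledge, every existence result for a three-dimensional free surface flow with general vorticity assumes that $\omega\in H^r$ for some $r>1.5$. A function in $C^\al$ need not belong to any $H^r$ with $r>\al$.

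We prove existence, uniqueness, and continuous dependence for
\[
u\in C^{1,\al},\qquad \Ga\in H^{3.5+\delta},\qquad u\cdot n\in H^{2+\delta}(\Ga),\qquad 0<\al<\delta<0.5 .
\]
The exponent $\al$ may be arbitrarily small, and the vorticity may be rough up to the surface. Apart from the endpoint $\delta=\al$, the last condition is the weakest one in the scale $H^r(\Ga)$ which implies $u\cdot n\in C^{1,\al}$. The surface loses no regularity, although it is much smoother than the velocity field which moves it.

The starting point is the idea of \cite{DKT} that the regularity of the interior may be separated from that of the boundary. With $D_t=\pa_t+u\cdot\nabla$, one estimates
\begin{equation}\label{EN}
\nn{D_t^2u}_{L^2(\Om)}^2+\nn{\bn(D_tu\cdot n)}_{L^2(\Ga)}^2,
\end{equation}
where $\bn$ is the tangential gradient; energies of this type also appear in \cite{Sc,CS,JL,HLY}. Troublesome terms are integrated by parts in time. The resulting terms have no sign, but they are absorbed because they have a lower degree than the energy. The velocity is then recovered, in a weaker norm, from the Cauchy invariance and a div-curl estimate. Now, a material derivative costs $3/2$ derivatives on a capillary wave, but it costs nothing on a H\"older flow in the absence of a boundary \cite{Ch}. Thus \eqref{EN} can be finite for a $C^{1,\al}$ velocity.

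Two terms prevent the known estimates from closing in this class. The first is $\dive D_t^2u$, which contains $\nabla u\,\nabla^2p$, a product of a $C^\al$ function and an $H^{0.5}$ function. We remove it by projecting onto divergence-free fields, as in the covariant derivative of \cite{SZ1}. The projection changes the normal trace by a function which has to be in $H^1(\Ga)$. This is ensured by Lemma~\ref{Lbil}, an estimate in the spirit of Dahlberg's bilinear inequality \cite{Da}. The second is a term of the type $D_t\kappa\,\dive_\Ga u$ in $D_t^2\kappa$. It has too little spatial regularity to be estimated directly, and too little time regularity to be integrated by parts. We split it using Bony's paraproduct \cite{Bo}, so that each piece has one of the two properties. The second piece enters the energy as a normal form correction (cf.~\cite{Sh}).

The outcome is a bound for the $H^4\times H^{2.5}$ norm of the surface and its velocity. It is linear, and its constants depend only on lower norms. Lemma~\ref{Lbil} also yields a Lipschitz estimate for the difference of two solutions. We interpolate between the two bounds by the method of Bona and Smith \cite{BS}, using Tao's frequency envelopes \cite{Ta} as in \cite{IPTT}.

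\section{The reference domain and the main statements}

Let $\Om_*$ be a bounded $C^\infty$ domain with a connected boundary $\Ga_*$. Denote by $n_*$, $A_*$, and $\nabla_*$ the outward normal, the shape operator, and the gradient on $\Ga_*$, and by $\mathcal H_*$ the harmonic extension to $\Om_*$. For a function $\zeta$ on $\Ga_*$, set
\[
\Phi=\mathrm{id}+\mathcal H_*(\zeta n_*).
\]
By Schauder theory, there is $\rho>0$ with the following property. If
\begin{equation}\label{small}
\nn{\zeta}_{C^{1,1/2}}\le2\rho,
\end{equation}
then $|\zeta|$ is less than half the reach of $\Ga_*$, we have $|\nabla\Phi-I|\le1/2$, and $\Phi$ is a diffeomorphism of $\overline{\Om_*}$ onto the closure of a domain $\Om_\zeta$. Its boundary is $\Ga_\zeta=\{y+\zeta(y)n_*(y):y\in\Ga_*\}$. The number $\rho$ is uniform over reference domains which are bounded in $C^{2,1/2}$ and whose reach is bounded from below. Smoothing the boundary, we see that every bounded domain with a connected $H^{3.5+\delta}$ boundary equals $\Om_\zeta$, with $\nn\zeta_{C^{1,1/2}}\le\rho$, for a suitable $\Om_*$.

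Functions on $\Ga=\Ga_\zeta$ are identified with functions on $\Ga_*$ through $\Phi$, and their Sobolev norms are those of $\Ga_*$. Put
\[
\nu=n_*-(I+\zeta A_*)^{-1}\nabla_*\zeta,\qquad \mu=|\nu|^{-1},\qquad J=\det(I+\zeta A_*).
\]
Then $n=\mu\nu$ and $\mu\,dS=J\,dS_*$. The condition \eqref{E4} reads $\pa_t\zeta=u\cdot\nu$, and on the boundary
\begin{equation}\label{W}
D_t=\pa_t+W\cdot\nabla_*,\qquad W=(I+\zeta A_*)^{-1}u^\top,
\end{equation}
where $u^\top$ is the component of $u$ tangent to $\Ga_*$.

A \emph{state} is a pair $(\zeta,u)$, where $\zeta$ satisfies \eqref{small} and $u$ is divergence-free in $\Om=\Om_\zeta$. We write
\[
v=u\circ\Phi,\qquad U=u\cdot n,\qquad \dot\zeta=u\cdot\nu=U/\mu,\qquad \sv=(\zeta,\dot\zeta),\qquad \XX^r=H^{r+1.5}(\Ga_*)\times H^r(\Ga_*).
\]
For a fixed $\al\in(0,0.5)$, the control norm is
\[
\MM=\nn{\sv}_{\XX^{2+\al}}+\nn{u}_{C^{1,\al}(\overline\Om)}.
\]
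A \emph{solution} on $[0,T]$ is a family of states with $\sup_t\MM<\infty$, such that $\zeta$ and $v$ are Lipschitz in time with values in $L^2$, and \eqref{E1}--\eqref{E4} hold with some $p\in L^\infty_tH^1(\Om(t))$. By Lemma~\ref{Lp} below, the pressure is then continuous up to the boundary and $C^{2,\al}$ in the interior.

\begin{Theorem}\label{T1}
Let $\sigma>0$ and $0<\al<\delta<0.5$. Assume that $(\zeta_0,u_0)$ is a state with
\begin{equation}\label{data}
\nn{\zeta_0}_{C^{1,1/2}}\le\rho,\qquad
\nn{\zeta_0}_{H^{3.5+\delta}}+\nn{\dot\zeta_0}_{H^{2+\delta}}+\nn{u_0}_{C^{1,\al}}\le R.
\end{equation}
Then there exist $T,C_*>0$, depending only on $R$, $\al$, $\delta$, $\sigma$, and $\Om_*$, and a unique solution on $[0,T]$ with these initial data. It satisfies $\sv\in C([0,T];\XX^{2+\delta})$, $v\in C([0,T];C^{1,\beta})$ for all $\beta<\al$, and
\begin{equation}\label{bound}
\nn{\zeta}_{H^{3.5+\delta}}+\nn{\pa_t\zeta}_{H^{2+\delta}}+\nn{u}_{C^{1,\al}}\le C_*,\qquad t\in[0,T].
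\end{equation}
If a sequence of data satisfies \eqref{data} and $(\sv(0),v(0))$ converges in $\XX^{2+\delta}\times L^2$, then $(\sv,v)$ converges in $C([0,T];\XX^{2+\delta}\times C^{1,\beta})$ for all $\beta<\al$.
\end{Theorem}

Uniqueness follows from the next statement.

\begin{Theorem}\label{T2}
Let $(\zeta,u)$ and $(\zeta',u')$ be two solutions on $[0,T]$ with control norms bounded by $M$. Then
\[
\nn{\sv'(t)-\sv(t)}_{\XX^{-0.5}}+\nn{v'(t)-v(t)}_{L^2}
\le Ce^{Ct}\bigl(\nn{\zeta'(0)-\zeta(0)}_{H^1}+\nn{v'(0)-v(0)}_{L^2}\bigr),
\]
where $C$ depends only on $M$, $\al$, $\sigma$, and $\Om_*$.
\end{Theorem}

\begin{Remark}
The condition $\dot\zeta_0\in H^{2+\delta}$ is equivalent to $u_0\cdot n\in H^{2+\delta}$, and there are no compatibility conditions. For instance, every divergence-free $C^{1,\al}$ field which is tangent to the boundary of a smooth drop is admissible. So is every divergence-free $u_0\in H^{2.5+\delta}$ in an $H^{3.5+\delta}$ drop. We make no claim about the endpoint $\al=0$ or about the limit $\sigma\to0$.
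\end{Remark}

Rescaling time, we set $\sigma=1$. To construct approximate solutions, we use the following known result.

\begin{Theorem}[{\cite[Theorem~B]{SZ2}, \cite[Theorem~1.1]{HLY}}]\label{T3}
Let $\Om(0)\subset\mathbb R^3$ be a bounded domain with an embedded $H^4$ boundary, and let $u_0\in H^3$ be divergence-free. Then \eqref{E1}--\eqref{E4} has a solution on a maximal interval $[0,T^\dagger)$, with $u$ continuous in $H^3$ and $\Ga$ continuous in $H^4$. If $T^\dagger<\infty$, then at least one of the following occurs:
\begin{enumerate}
\item[(a)] the boundary intersects itself at the time $T^\dagger$;
\item[(b)] $\limsup_{t\to T^\dagger}(\nn\kappa_{H^{1.5}}+\nn\Ga_{H^{2+\ep}}+\nn{u\cdot n}_{H^{2.5}})=\infty$ for every small $\ep>0$;
\item[(c)] $\int_0^{T^\dagger}\nn{\nabla u}_{L^\infty}\,dt=\infty$.
\end{enumerate}
\end{Theorem}

We call a solution \emph{regular} if $\zeta\in C_tH^4$ and $v\in C_tH^3$. The solutions of Theorem~\ref{T3} are regular as long as they satisfy \eqref{small}.

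\section{Preliminary estimates}\label{S3}

In Sections~\ref{S3}--\ref{S9}, all states satisfy $\MM\le M$, and the constants implied by $\les$ depend only on $M$, $\al$, and $\Om_*$. The top order norm is
\[
E=1+\nn\zeta_{H^4}+\nn{\dot\zeta}_{H^{2.5}},
\]
and it is assumed to be finite whenever it appears. Repeated indices are summed. We write $\bp_i=\pa_i-n_i\pa_n$ for the components of $\bn$, and
\[
A_{ij}=\bp_in_j,\qquad \kappa=A_{ii},\qquad \dive_\Ga X=\bp_iX^i,\qquad \Delta_\Ga=\bp_i\bp_i.
\]

On $\Ga_*$, the space $C^\gamma$ multiplies $H^r$ for $|r|<\gamma$, Lipschitz functions multiply $H^r$ for $|r|\le1$, and $H^s$ with $s>1$ multiplies $H^r$ for $|r|\le s$. Also, $H^{0.5}\subset L^4$ and
\begin{equation}\label{prod}
\nn{fg}_{H^{0.5}}\les\nn f_{H^{0.5+\al}}\nn g_{H^1}.
\end{equation}

\begin{Lemma}\label{Lgeo}
The following statements hold.
\begin{enumerate}
\item[(i)] $\nn\Phi_{C^{2,0.5+\al}}+\nn{n}_{H^{2.5+\al}}+\nn{\mu^{\pm1}}_{H^{2.5+\al}}+\nn A_{H^{1.5+\al}}+\nn W_{C^{1,\al}}\les1$. In particular, $\nn A_{C^{0.5+\al}}\les1$, and $\nn U_{H^r}$ is comparable to $\nn{\dot\zeta}_{H^r}$ for $0\le r\le2.5$.
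\item[(ii)] $\bp_i\colon H^{r+1}\to H^r$ is bounded for $-1\le r\le1.5$, and $\nn f_{H^{2.5}}\les\nn{\Delta_\Ga f}_{H^{0.5}}+\nn f_{L^2}$.
\item[(iii)] If $\zeta\in H^4$, then $\nn\kappa_{H^2}\les1+\nn\zeta_{H^4}\les1+\nn\kappa_{H^2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Lgeo}]
We have $H^{3.5+\al}(\Ga_*)\subset C^{2,0.5+\al}$. The functions $n$, $\mu^{\pm1}$, and the coefficients of $\bp_i$ are smooth functions of $(y,\zeta,\nabla_*\zeta)$. This gives (i), the first part of (ii), and the first inequality in (iii). The lower order coefficients of $\Delta_\Ga$ are in $C^{0.5+\al}$ and the leading ones are in $C^{1,0.5+\al}$, so the second part of (ii) is the usual elliptic estimate.

In a chart, $\kappa=-a^{kl}\pa_{kl}\zeta+a^0$, where $a^{kl}$ is uniformly elliptic and $a^{kl},a^0$ are smooth functions of $(y,\zeta,\nabla\zeta)$. Since $\pa^2\zeta$ is bounded, two differentiations give
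\[
|a^{kl}\pa_{kl}\pa^2\zeta|\les1+|\pa^3\zeta|+|\pa^2\kappa|.
\]
The $H^2$ estimate for $\pa^2\zeta$ then completes the proof of (iii).
\end{proof}

After a pull-back by $\Phi$, the Laplacian in $\Om$ becomes a divergence form operator in the smooth domain $\Om_*$. Its coefficients are in $C^{1,0.5+\al}$, and thus multiply $H^r$ for $0\le r\le1.5$. Hence the classical estimates hold with uniform constants (cf.~\cite{GT,Gr,SZ1}). Namely, the trace maps $H^r(\Om)$ to $H^{r-0.5}(\Ga)$ for $0.5<r\le2.5$, and for $f\in H^1(\Om)$ we have
\begin{align}
&\nn f_{H^{2+r}}\les\nn{\Delta f}_{H^r}+\nn f_{H^{1.5+r}(\Ga)},\qquad 0\le r\le0.5,\label{Dir}\\
&\nn f_{H^{2.5}}\les\nn{\pa_nf}_{H^1(\Ga)}+\nn f_{L^2}\qquad\text{if }\Delta f=0,\label{Neu}\\
&\nn f_{C^{2,\al}}\les\nn{\Delta f}_{C^\al}\qquad\text{if }f|_\Ga=0.\label{Sch}
\end{align}
Moreover,
\begin{equation}\label{ntr}
\nn{Y\cdot n}_{H^{-0.5}(\Ga)}\les\nn Y_{L^2}\qquad\text{if }\dive Y=0.
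\end{equation}

We also need the standard identities (cf.~\cite[Section~3]{SZ1})
\begin{equation}\label{kin}
\begin{split}
&D_tn_i=m_i:=-n_j\bp_iu^j,\qquad D_t\,dS=\dive_\Ga u\,dS,\qquad \bp_iA_{ij}=\bp_j\kappa-|A|^2n_j,\\
&[D_t,\pa_i]=-\pa_iu^j\pa_j,\qquad [D_t,\bp_i]=-S_{ij}\bp_j,\qquad S_{ij}:=\bp_iu^j+n_im_j.
\end{split}
\end{equation}
Every solution has a Lagrangian flow $\eta(t)\colon\overline{\Om(0)}\to\overline{\Om(t)}$. It is a volume preserving $C^1$ diffeomorphism, and $\nabla\eta$ is Lipschitz in time with values in $L^\infty$. The following identity is used in both of our energy estimates.

\begin{Lemma}\label{Lproj}
Along a solution, assume that $Y,D_tY\in L^2_tL^2$ and $\pi\in L^2_tH^1$ satisfy $D_tY+\nabla\pi=G$. Let $\chi\in H^1_0(\Om)$ solve $\Delta\chi=\dive Y$, and set $\tilde Y=Y-\nabla\chi$. Then $\nn{\tilde Y}_{L^2}^2$ is absolutely continuous, and
\[
\frac12\frac d{dt}\nn{\tilde Y}_{L^2}^2+\int_\Ga\pi\,\tilde Y\cdot n=\int_\Om\tilde Y^i\bigl(G_i+\pa_iu^j\pa_j\chi\bigr).
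\]
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Lproj}]
In the Lagrangian variables, $\chi$ solves a coercive problem in $H^1_0(\Om(0))$ whose coefficients are Lipschitz in time. Taking difference quotients, we get $D_t\chi\in L^2_tH^1_0$. By \eqref{kin},
\[
D_t\tilde Y_i=G_i-\pa_i\pi-\pa_iD_t\chi+\pa_iu^j\pa_j\chi.
\]
We multiply by $\tilde Y^i$ and integrate. Since $\dive\tilde Y=0$ and $D_t\chi$ vanishes on $\Ga$, the third term does not contribute.
\end{proof}

\section{Pressure estimates}

Denote
\[
w=D_tu=-\nabla p,\qquad N=w\cdot n.
\]
The divergence of \eqref{E1} shows that $p=p_0+p_1$, where
\[
-\Delta p_0=\pa_iu^j\pa_ju^i,\quad p_0|_\Ga=0,\qquad\qquad \Delta p_1=0,\quad p_1|_\Ga=\kappa.
\]

\begin{Lemma}\label{Lp}
We have
\begin{align}
&\nn{p_0}_{C^{2,\al}}+\nn{p_1}_{H^{2+\al}}+\nn w_{H^1}+\nn w_{H^{0.5+\al}(\Ga)}\les1,\label{plow}\\
&\nn{p_1}_{H^{2.5}}+\nn w_{H^1(\Ga)}\les E.\label{phigh}
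\end{align}
If $\zeta\in H^4$, then also
\begin{equation}\label{zN}
\nn\zeta_{H^4}\les1+\nn{\bn N}_{L^2(\Ga)}.
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Lp}]
The first two inequalities follow from \eqref{Dir}, \eqref{Sch}, Lemma~\ref{Lgeo}, and the trace theorem. Since $\pa_np_1=-N-\pa_np_0$, the estimates \eqref{Neu} and \eqref{plow} give
\[
\nn\kappa_{H^2}\les\nn{p_1}_{H^{2.5}}\les1+\nn{\bn N}_{L^2}.
\]
Then \eqref{zN} follows from Lemma~\ref{Lgeo}(iii).
\end{proof}

By \eqref{Dir}, the normal derivative of a Dirichlet solution is in $H^1(\Ga)$ if the source is in $H^{0.5}$. Multiplication by a $C^\al$ function does not preserve $H^{0.5}$. The next lemma shows that it does preserve this conclusion.

\begin{Lemma}\label{Lbil}
Let $b\in C^\al(\overline\Om)$ and $F\in H^{0.5}(\Om)$. If $\chi\in H^1_0(\Om)$ solves $\Delta\chi=bF$, then
\[
\nn{\pa_n\chi}_{H^1(\Ga)}\les\nn b_{C^\al}\nn F_{H^{0.5}}.
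\]
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Lbil}]
Assume that $\nn b_{C^\al}=1$, and let $d$ be the distance to $\Ga$. Hardy's inequality \cite[Theorem~1.4.4.3]{Gr} gives
\begin{equation}\label{Hardy}
\nn{d^{\al-0.5}F}_{L^2}\les\nn F_{H^{0.5-\al}}\les\nn F_{H^{0.5}}.
\end{equation}
Let $b_1$ be the Whitney extension of $b|_\Ga$ \cite[Chapter~VI]{St}, and put $b_2=b-b_1$. Then
\[
\nn{b_1}_{C^\al}\les1,\qquad|\nabla b_1|\les d^{\al-1},\qquad|b_2|\les d^\al.
\]
We use the gradient bound for $|x-y|<d(x)/2$ and the H\"older bound otherwise. Since $\al<0.5$, this yields
\[
\int_\Om\frac{|b_1(x)-b_1(y)|^2}{|x-y|^4}\,dy\les d(x)^{2\al-1}.
\]
The double integral formula for the $H^{0.5}$ norm and \eqref{Hardy} then imply $\nn{b_1F}_{H^{0.5}}\les\nn F_{H^{0.5}}$.

The function $b_2F$ has no such regularity, but it may be replaced by one that does. Let $\phi\in C_0^\infty(B_{1/2})$ be radial with $\int\phi=1$, and define
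\[
\mathcal RG(y)=\int_\Om G(x)\,d(x)^{-3}\phi\Bigl(\frac{y-x}{d(x)}\Bigr)dx.
\]
On the support of the kernel, $d(x)$ and $d(y)$ are comparable. By Schur's test, $\nn{\mathcal RG}_{L^2}\les\nn G_{L^2}$ and $\nn{\mathcal RG}_{H^1}\les\nn{G/d}_{L^2}$. Interpolating and using \eqref{Hardy}, we get
\[
\nn{\mathcal R(b_2F)}_{H^{0.5}}\les\nn{d^{-0.5}b_2F}_{L^2}\les\nn F_{H^{0.5}}.
\]
Let $\chi'\in H^1_0$ solve $\Delta\chi'=b_1F+\mathcal R(b_2F)$. For every harmonic $h\in H^1(\Om)$, the mean value property gives $\int_\Om h\,\mathcal RG=\int_\Om hG$. Hence, by Green's formula,
\[
\int_\Ga h\,\pa_n(\chi-\chi')=\int_\Om h\,\Delta(\chi-\chi')=0.
\]
Thus $\pa_n\chi=\pa_n\chi'$. The lemma now follows from \eqref{Dir} with $r=0.5$ and the trace theorem.
\end{proof}

\section{A paraproduct estimate}

In this section, all functions are defined on $\Ga_*$, and $D_t$ is given by \eqref{W}.

\begin{Lemma}\label{Lpara}
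There is a bilinear operator $\Pi$, independent of time, such that
\begin{align}
&\nn{fh-\Pi(f,h)}_{H^{0.5}}\les\nn f_{H^{0.5}}\nn h_{C^\al},\qquad
\nn{\Pi(f,h)}_{L^2}\les\nn f_{L^2}\nn h_{C^\al},\label{pi1}\\
&\nn{D_t\Pi(f,h)}_{H^{-1}}\les\bigl(\nn f_{L^2}+\nn{D_tf}_{H^{-1}}\bigr)\nn h_{C^\al}+\nn f_{L^2}\nn{D_th}_{L^2}.\label{pi2}
\end{align}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Lpara}]
Let $P_k$, $k\ge0$, be the Littlewood--Paley operators on $\mathbb R^2$, and set
\[
T_fh=\sum_{k\ge3}P_{\le k-3}f\,P_kh.
\]
Choose smooth cut-off functions $\theta_l$, supported in charts, with $\sum_l\theta_l^3=1$. We define $\Pi(f,h)=\sum_l\theta_l\,T_{\theta_lf}(\theta_lh)$. The functions $D_t\theta_l=W\cdot\nabla_*\theta_l$ are Lipschitz. It is therefore sufficient to prove the estimates for $T$ on $\mathbb R^2$, with a bounded Lipschitz field $W$.

We have $fh-T_fh=\sum_kP_kf\,P_{\le k+2}h$, and the $k$-th term has its spectrum in a ball of radius $C2^k$. This gives the first bound in \eqref{pi1}. The second follows from $\nn{P_kh}_{L^\infty}\les2^{-k\al}\nn h_{C^\al}$. Next,
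\[
D_tT_fh=T_{D_tf}h+T_fD_th+\sum_k[W\cdot\nabla,P_{\le k-3}]f\;P_kh+\sum_kP_{\le k-3}f\;[W\cdot\nabla,P_k]h.
\]
The $k$-th term of a paraproduct has its spectrum in an annulus of size $2^k$. Thus
\[
\nn{T_{D_tf}h}_{H^{-1}}\les\sum_k2^{-k}\nn{P_{\le k-3}D_tf}_{L^2}2^{-k\al}\nn h_{C^\al}\les\nn{D_tf}_{H^{-1}}\nn h_{C^\al}.
\]
By Bernstein's inequality,
\[
\nn{T_fD_th}_{H^{-1}}^2\les\sum_k2^{-2k}\nn{P_{\le k-3}f}_{L^\infty}^2\nn{P_kD_th}_{L^2}^2\les\nn f_{L^2}^2\nn{D_th}_{L^2}^2.
\]
Let $\varphi_k$ be the kernel of $P_k$. Then
\[
[W\cdot\nabla,P_k]h(x)=\int\varphi_k(x-y)\bigl(W(x)-W(y)\bigr)\cdot\nabla_y\bigl(h(y)-h(x)\bigr)dy,
\]
and an integration by parts bounds this by $C2^{-k\al}\nn h_{C^\al}$. Similarly, $\nn{[W\cdot\nabla,P_{\le k}]f}_{L^2}\les\nn f_{L^2}$. Hence the last two sums converge in $L^2$ and are bounded by $C\nn f_{L^2}\nn h_{C^\al}$.
\end{proof}

\section{The second material derivative of the curvature}

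In this and the next section, the solution is regular. Its flow then belongs to $C^1_tH^3(\Om(0))$. A pull-back by $\eta$ turns $D_t$ into $\pa_t$. It turns $\pa_i$ and $\bp_i$ into first order operators with coefficients in $C^1_tH^2(\Om(0))$ and $C^1_tH^{1.5}(\Ga(0))$, respectively, and the latter space also contains $n$. These coefficients multiply all the Sobolev spaces on which they act below. Thus \eqref{kin} and the Leibniz rule hold in the sense of distributions. The $H^3$ regularity is used only for such qualitative purposes, and no constant depends on it.

Denote $D_t^\sharp q=D_tq+q\dive_\Ga u$, so that
\[
\frac d{dt}\int_\Ga q\phi=\int_\Ga\bigl(qD_t\phi+\phi D_t^\sharp q\bigr).
\]

\begin{Lemma}\label{Lcurv}
We have
\begin{equation}\label{K}
\nn{D_t\kappa}_{L^2}\les1,\qquad
\nn{D_t\kappa}_{H^{0.5}}+\nn{w\cdot m}_{H^1(\Ga)}\les E,\qquad
\nn{\dot\zeta}_{H^{2.5}}\les1+\nn{D_t\kappa}_{H^{0.5}}.
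\end{equation}
Moreover,
\begin{equation}\label{dec}
D_t^2\kappa+\tfrac12|w|^2=-\Delta_\Ga N+g+q\quad\text{on }\Ga,
\end{equation}
where
\begin{equation}\label{gq}
\nn g_{H^{0.5}}\les E,\qquad\nn q_{H^{-1}}\les1,\qquad\nn{D_t^\sharp q}_{H^{-1}}\les E.
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Lcurv}]
Let $h$ stand for any polynomial in the components of $n$ and $\bn u$. The components of $m$ and $S$ are of this type. By \eqref{kin} and \eqref{phigh},
\begin{equation}\label{h}
\nn h_{C^\al}\les1,\qquad\nn{D_th}_{L^2}\les1+\nn{\bn w}_{L^2}\les E.
\end{equation}
Since $m_j=-\bp_jU+A_{jk}u^k$, the tensor
\begin{equation}\label{f}
f_{ij}:=\bp_im_j-A_{jk}\bp_iu^k=-\bp_i\bp_jU+u^k\bp_iA_{jk}
\end{equation}
can be written without derivatives of the tangential velocity. By Lemma~\ref{Lgeo},
\begin{equation}\label{fb}
\nn f_{L^2}+\nn{\bn m}_{L^2}\les1,\qquad\nn f_{H^{0.5}}+\nn{\bn m}_{L^4}\les E.
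\end{equation}
Also, $D_tA_{ij}=\bp_im_j-S_{ik}A_{kj}$, and thus $\nn{D_tA}_{L^2}\les1$. Differentiating the first expression in \eqref{f}, we find
\[
D_tf_{ij}=\bp_iD_tm_j-S_{ik}\bp_km_j-(D_tA_{jk})\bp_iu^k-A_{jk}D_t\bp_iu^k.
\]
Together with \eqref{h} and \eqref{fb}, this gives
\begin{equation}\label{Dtf}
\nn{D_tf}_{H^{-1}}\les E.
\end{equation}

For a vector field $X$ on $\Ga$, set
\begin{equation}\label{L}
\mathcal LX=-\bp_i(n_j\bp_iX^j)-A_{ij}\bp_iX^j=-\Delta_\Ga(X\cdot n)-|A|^2X\cdot n+X\cdot\bn\kappa.
\end{equation}
The two expressions agree by the formula for $\bp_iA_{ij}$ in \eqref{kin}. We have $D_t\kappa=f_{ii}=\mathcal Lu$, so the bounds on $D_t\kappa$ in \eqref{K} follow from \eqref{fb}. The last two terms of $\mathcal Lu$ in \eqref{L} are bounded in $H^{0.5}$ by a constant. Hence Lemma~\ref{Lgeo}(ii) gives the bound on $\dot\zeta$. To complete the proof of \eqref{K}, note that
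\[
\nn{w\cdot m}_{H^1}\les\nn w_{H^1(\Ga)}\nn m_{L^\infty}+\nn w_{L^4(\Ga)}\nn{\bn m}_{L^4}\les E.
\]

Now we apply $D_t$ to $D_t\kappa=\bp_im_i-A_{ij}\bp_iu^j$. By \eqref{kin},
\[
D_tm_i=-n_j\bp_iw^j+B_i-n_i|m|^2,\qquad B_i:=-2m_j\bp_iu^j,
\]
and the field $B$ is tangent to $\Ga$. Therefore,
\[
D_t^2\kappa=\mathcal Lw+\dive_\Ga B-\kappa|m|^2-S_{ik}\bp_km_i-\bp_iu^j\bp_im_j+S_{ik}A_{kj}\bp_iu^j+A_{ij}S_{ik}\bp_ku^j.
\]
We express $\bn m$ through \eqref{f}. With finite sums over the components of $f$ and $A$, this gives
\[
D_t^2\kappa=\mathcal Lw+\dive_\Ga B+\sum fh+\sum Ah.
\]
Thus \eqref{dec} holds with
\begin{align*}
g&=-|A|^2N+w\cdot\bn\kappa+\tfrac12|w|^2+\sum\bigl(fh-\Pi(f,h)\bigr),\\
q&=\dive_\Ga B+q_1,\qquad q_1=\sum\Pi(f,h)+\sum Ah.
\end{align*}
The bound on $g$ follows from \eqref{prod}, Lemmas~\ref{Lgeo}(i) and~\ref{Lp}, \eqref{pi1}, and \eqref{fb}. By Lemma~\ref{Lpara} and \eqref{h}--\eqref{Dtf}, we have $\nn{q_1}_{L^2}\les1$ and $\nn{D_tq_1}_{H^{-1}}\les E$. Since $\dive_\Ga u$ is bounded, $q_1$ satisfies the bounds stated for $q$.

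Finally, $\nn{\dive_\Ga B}_{H^{-1}}\les\nn B_{L^2}\les1$. For a test function with $D_t\phi=0$,
\[
\int_\Ga\phi\,D_t^\sharp\dive_\Ga B=-\frac d{dt}\int_\Ga B\cdot\bn\phi
=-\int_\Ga D_t^\sharp B\cdot\bn\phi+\int_\Ga B_iS_{ij}\bp_j\phi.
\]
By \eqref{h}, the right side is bounded in absolute value by $CE\nn\phi_{H^1}$.
\end{proof}

\section{The $L^2$ estimate on $D_t^2u$}

\begin{Lemma}\label{Len}
A regular solution with $\MM\le M$ on $[0,T]$ satisfies
\[
E(t)\le Ce^{Ct}E(0),\qquad t\in[0,T],
\]
where $C$ depends only on $M$, $\al$, and $\Om_*$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Len}]
{\bf The equations.} In the Lagrangian variables, $p$ solves a Dirichlet problem whose coefficients are Lipschitz in time. The source is Lipschitz in time with values in $L^2$ by \eqref{plow}, and the boundary value is Lipschitz with values in $H^{0.5}$ by \eqref{K}. Hence $D_tp\in L^\infty_tH^1$. By \eqref{kin}, the field $z=D_tw$ is given by
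\begin{equation}\label{z}
z_i=-\pa_iD_tp-\pa_iu^jw_j,
\end{equation}
and it belongs to $L^\infty_tL^2$. We apply $D_t$ to \eqref{z} and use \eqref{z} again to eliminate $\nabla D_tp$. We also apply $D_t$ to $\dive w=\pa_iu^j\pa_ju^i$. The resulting identities, which also appear in \cite[Section~2]{HLY}, are
\begin{align}
&D_tz+\nabla\pi=G,\qquad \pi=D_t^2p+\tfrac12|w|^2,\qquad G_i=-2\pa_iu^jz_j,\label{Dz}\\
&\dive z=3\pa_iu^j\pa_jw^i-2\pa_iu^j\pa_ju^k\pa_ku^i.\label{divz}
\end{align}
Let $\chi\in H^1_0$ solve $\Delta\chi=\dive z$, and put $\tilde z=z-\nabla\chi$. By \eqref{plow} and \eqref{divz}, we have $\dive z=b_0+b^{ij}\pa_{ij}p_1$, where $b_0$ and $b^{ij}$ are bounded in $C^\al$. Hence Lemmas~\ref{Lp} and~\ref{Lbil} give
\begin{equation}\label{chi}
\nn{\nabla\chi}_{L^2}\les1,\qquad\nn{\pa_n\chi}_{H^1(\Ga)}\les E.
\end{equation}
On the boundary, we have
\begin{equation}\label{bdry}
\tilde z\cdot n=D_tN-r,\qquad \pi=-\Delta_\Ga N+g+q,
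\end{equation}
where $r=w\cdot m+\pa_n\chi$. By \eqref{K} and \eqref{chi}, $\nn r_{H^1}\les E$.

{\bf The energy.} Define
\[
\EE=\frac12\nn{\tilde z}_{L^2}^2+\frac12\nn{\bn N}_{L^2(\Ga)}^2+\int_\Ga qN.
\]
We claim that, for a sufficiently large $C_0\les1$ and almost every $t$,
\begin{equation}\label{coer}
E^2\les\EE+C_0\les E^2.
\end{equation}
The last term in $\EE$ has no sign, but it is only of degree one in the top order norms. Indeed, \eqref{gq} and \eqref{plow} give
\[
\Bigl|\int_\Ga qN\Bigr|\le C\nn N_{H^1}\le\frac14\nn{\bn N}_{L^2}^2+C.
\]
By \eqref{z}, \eqref{chi}, and \eqref{plow}, we have $\nn{\nabla D_tp}_{L^2}\les1+\nn{\tilde z}_{L^2}$. The trace of $D_tp$ is $D_t\kappa$, which is bounded in $L^2$. Thus the Poincar\'e and trace inequalities imply $\nn{D_t\kappa}_{H^{0.5}}\les1+\nn{\tilde z}_{L^2}$. With \eqref{K} and \eqref{zN}, this proves the lower bound in \eqref{coer}. For the upper bound, $\nn{\bn N}_{L^2}\les E$ by \eqref{phigh}. Also, by \eqref{z}, \eqref{ntr}, and \eqref{K},
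\[
\nn{\tilde z}_{L^2}^2=\int_\Om\tilde z\cdot z=-\int_\Ga D_t\kappa\,\tilde z\cdot n-\int_\Om\tilde z^i\pa_iu^jw_j\les E\nn{\tilde z}_{L^2}.
\]

{\bf The energy identity.} We show next that, in the sense of distributions in time,
\begin{equation}\label{id}
\begin{split}
\frac{d\EE}{dt}&=\int_\Om\tilde z^i\bigl(G_i+\pa_iu^j\pa_j\chi\bigr)-\int_\Ga g\,\tilde z\cdot n
+\int_\Ga\bigl(\bn N\cdot\bn r+qr+ND_t^\sharp q\bigr)\\
&\qquad+\int_\Ga\Bigl(\frac12\dive_\Ga u\,|\bn N|^2-S_{ij}\bp_iN\bp_jN\Bigr).
\end{split}
\end{equation}
Assume for a moment that $D_tz\in L^2_tL^2$, $\pi\in L^2_tH^1$, and $D_tN\in L^2_tH^1(\Ga)$. Then Lemma~\ref{Lproj} applies to \eqref{Dz}. By \eqref{bdry}, its boundary term equals
\[
\int_\Ga g\,\tilde z\cdot n+\int_\Ga\bn N\cdot\bn(D_tN-r)+\int_\Ga q(D_tN-r).
\]
Integrating by parts in time in the two terms which contain $D_tN$, and using \eqref{kin}, we obtain \eqref{id}.

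To remove the assumption, we pass to the Lagrangian variables and denote mollification in time by a subscript $\ep$. All convergences in this paragraph are local in time. We use Friedrichs' lemma in the following form. Let $\mathcal B(t)\colon\mathsf X\to\mathsf Y$ be a $C^1$ family of bounded operators between Hilbert spaces, and let $\phi\in L^2_t\mathsf X$. Then
\[
\mathcal B\phi_\ep-(\mathcal B\phi)_\ep\to0\ \text{ in }H^1_t\mathsf Y,\qquad
\mathcal B\pa_t\phi_\ep-(\mathcal B\pa_t\phi)_\ep\to0\ \text{ in }L^2_t\mathsf Y.
\]
For a regular solution, $w\in L^\infty_tH^{1.5}$, $\dive z\in L^\infty_tH^{0.5}$, and $D_tq\in L^\infty_tH^{-1}$, since $\nabla u\in C_tH^2$. Put $N^\ep=w_\ep\cdot n$, and define $\chi^\ep$ and $\tilde z^\ep$ using $z_\ep=D_tw_\ep$ in place of $z$. We apply Friedrichs' lemma three times.
\begin{enumerate}
\item[(a)] With $\mathcal B=\nabla\colon H^1\to L^2$ and $\phi=D_tp$, we get $D_tz_\ep+\nabla\pi_\ep=G^\ep$, where $G^\ep\to G$ in $L^2_tL^2$.
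\item[(b)] With $\mathcal B=\dive\colon H^{1.5}\to H^{0.5}$ and $\phi=w$, we get $\dive z_\ep\to\dive z$ in $L^2_tH^{0.5}$. Hence $\chi^\ep\to\chi$ in $L^2_tH^{2.5}$. Therefore $\tilde z^\ep\cdot n=D_tN^\ep-r^\ep$, where $r^\ep=w_\ep\cdot m+\pa_n\chi^\ep\to r$ in $L^2_tH^1(\Ga)$.
\item[(c)] With $\mathcal B\phi=\Delta_\Ga(\phi\cdot n)$, acting from $H^1(\Ga)$ to $H^{-1}(\Ga)$, and $\phi=w$, we get $\pi_\ep=-\Delta_\Ga N^\ep+g_\ep+q^\ep$ on $\Ga$, where $q^\ep\to q$ in $H^1_tH^{-1}(\Ga)$.
\end{enumerate}
The mollified functions have the regularity assumed in the previous paragraph, and thus they satisfy \eqref{id}. Moreover, $\tilde z^\ep\to\tilde z$ in $L^2_tL^2$, $N^\ep\to N$ in $L^2_tH^1$, and $g_\ep\to g$ in $L^2_tH^{0.5}$. Hence the energy and every term on the right side of \eqref{id} converge in $L^1_t$. This proves \eqref{id}.

{\bf Conclusion.} We use \eqref{ntr}, \eqref{gq}, \eqref{chi}, and $\nn{\tilde z}_{L^2}+\nn N_{H^1}+\nn r_{H^1}\les E$. These show that every term on the right side of \eqref{id} is bounded by $CE^2$. By \eqref{coer} and the Gronwall lemma, $E(t)\le Ce^{C(t-s)}E(s)$ for almost all $s<t$. Since $E$ is continuous for a regular solution, the lemma follows.
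\end{proof}

\section{The difference of two solutions}

We compare two solutions at corresponding points of their domains, and not on the intersection of the domains. The normal derivative of the velocity then does not enter the boundary condition. The price is a divergence, which is handled by Lemma~\ref{Lbil}. No regularity beyond $\MM\le M$ is needed in this section.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\xi=\zeta'-\zeta$ and
\[
\Psi=\Phi'\circ\Phi^{-1}=\mathrm{id}+\Theta,\qquad\Theta=\mathcal H_*(\xi n_*)\circ\Phi^{-1}.
\]
On $\Om=\Om(t)$, define $Y=u'\circ\Psi-u$ and $\pi=p'\circ\Psi-p$. The norm $\nn Y_{L^2}$ is comparable to $\nn{v'-v}_{L^2}$. Since $\mathcal H_*\colon H^r(\Ga_*)\to H^{r+0.5}(\Om_*)$ for $r\ge-0.5$,
\begin{equation}\label{Th}
\nn\Theta_{H^{1.5}}\les\nn\xi_{H^1},\qquad\nn{D_t\Theta}_{L^2}\les\nn{\pa_t\xi}_{H^{-0.5}}+\nn\xi_{H^1}.
\end{equation}
The chain rule gives
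\begin{align*}
&D_tY+\nabla\pi=G:=\nabla\Theta^j\,(\pa_jp')\circ\Psi+(D_t\Theta-Y)^j\,(\pa_ju')\circ\Psi,\\
&\dive Y=\pa_i\Theta^j\,(\pa_ju'^{\,i})\circ\Psi.
\end{align*}
Define $\chi$ and $\tilde Y$ as in Lemma~\ref{Lproj}, and set
\[
D=\nn{\tilde Y}_{L^2}+\nn\xi_{H^1}.
\]
By Lemma~\ref{Lbil} and \eqref{Th},
\begin{equation}\label{chi2}
\nn{\nabla\chi}_{L^2}+\nn{\pa_n\chi}_{H^1(\Ga)}\les\nn\xi_{H^1}.
\end{equation}
Thus $D$ is comparable to $\nn Y_{L^2}+\nn\xi_{H^1}$.

Next, we subtract the kinematic conditions. We have $\pa_t\xi=Y\cdot\nu+u'\cdot(\nu'-\nu)$, which by the definition of $\nu$ reads
\[
\pa_t\xi+W'\cdot\nabla_*\xi=Y\cdot\nu+c\,\xi,\qquad c=W'\cdot A_*(I+\zeta A_*)^{-1}\nabla_*\zeta.
\]
The function $c$ is Lipschitz on $\Ga_*$. Hence, by \eqref{chi2},
\begin{equation}\label{Yn}
\mu^{-1}\tilde Y\cdot n=\pa_t\xi+W'\cdot\nabla_*\xi-r,\qquad r=c\,\xi+\mu^{-1}\pa_n\chi,\qquad\nn r_{H^1}\les D.
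\end{equation}
With \eqref{ntr}, this implies
\begin{equation}\label{xit}
\nn{\pa_t\xi}_{H^{-0.5}}\les D.
\end{equation}
Since $\nn{\nabla\Theta}_{L^3}\nn{\nabla p'}_{L^6}\les D$ by \eqref{Th} and \eqref{plow}, we obtain $\nn G_{L^2}\les D$. Lemma~\ref{Lproj} then yields
\begin{equation}\label{dY}
\frac12\frac d{dt}\nn{\tilde Y}_{L^2}^2+\int_\Ga(\kappa'-\kappa)\,\tilde Y\cdot n\,dS=O(D^2).
\end{equation}

To treat the boundary term, we use the variational structure of the curvature. The area of $\Ga_\zeta$ is $\int_{\Ga_*}L(y,\zeta,\nabla_*\zeta)\,dS_*$, where $L=J|\nu|$ is smooth and strictly convex in its last variable $P$. The first variation formula reads $J\kappa=-\dive_*L_P+L_\zeta$. Let $a$, $b$, and $e$ be the averages of $L_{PP}$, $L_{P\zeta}$, and $L_{\zeta\zeta}$ over the segment from $\zeta$ to $\zeta'$. Then
\[
J'\kappa'-J\kappa=-\dive_*(a\nabla_*\xi+b\,\xi)+b\cdot\nabla_*\xi+e\,\xi.
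\]
The first order terms which involve $b$ cancel, and thus
\[
J(\kappa'-\kappa)=-\dive_*(a\nabla_*\xi)+c_1\xi,\qquad\nn{c_1}_{C^{0.5+\al}}\les1.
\]
The matrix $a$ is symmetric and uniformly positive. It is Lipschitz in $(t,y)$, since $\nabla_*^2\zeta$ and $\nabla_*\pa_t\zeta$ are bounded, and likewise for $\zeta'$. Using $dS=\mu^{-1}J\,dS_*$ and \eqref{Yn}, we get
\begin{align*}
\int_\Ga(\kappa'-\kappa)\,\tilde Y\cdot n\,dS
&=\int_{\Ga_*}a\nabla_*\xi\cdot\nabla_*\bigl(\pa_t\xi+W'\cdot\nabla_*\xi-r\bigr)+\int_{\Ga_*}c_1\xi\,\mu^{-1}\tilde Y\cdot n\\
&=\frac12\frac d{dt}\int_{\Ga_*}a\nabla_*\xi\cdot\nabla_*\xi+O(D^2).
\end{align*}
In the last step, we integrated by parts in the term with $W'$, and we applied \eqref{ntr} to the term with $c_1$. Finally, \eqref{xit} gives $\frac d{dt}\nn\xi_{L^2}^2=O(D^2)$. Combining this with \eqref{dY}, we arrive at
\[
\frac d{dt}\Bigl(\nn{\tilde Y}_{L^2}^2+\int_{\Ga_*}\bigl(a\nabla_*\xi\cdot\nabla_*\xi+\xi^2\bigr)\Bigr)\les D^2.
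\]
The quantity in parentheses is comparable to $D^2$. The Gronwall lemma and \eqref{xit} conclude the proof.
\end{proof}

\section{A div-curl estimate and the Cauchy invariance}\label{S9}

\begin{Lemma}\label{Ldc}
{\rm(i)} Every state with $\MM<\infty$ satisfies
\begin{equation}\label{dc}
\nn u_{C^{1,\al}}\le C\bigl(\nn\omega_{C^\al}+\nn{\dot\zeta}_{H^{2+\al}}+\nn u_{L^2}\bigr),
\end{equation}
where $C$ depends on the state only through a bound for $\nn\zeta_{H^{3.5+\al}}$.

{\rm(ii)} A regular solution with $\MM\le M$ satisfies, for $0\le t\le1$,
\begin{align}
&\nn{\omega(t)}_{C^\al}+\nn{u(t)}_{L^2}\le\nn{\omega(0)}_{C^\al}+\nn{u(0)}_{L^2}+Ct,\label{om}\\
&\nn{\sv(t)-\sv(0)}_{\XX^{-0.5}}\les t.\label{st}
\end{align}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{Ldc}]
(i) We include the argument in order to track the constant. Let $\omega_{ji}=\pa_ju^i-\pa_iu^j$, so that $\Delta u^i=\pa_j\omega_{ji}$. Let $\tilde n\in C^{1,\al}(\overline\Om)$ be the harmonic extension of $n$. Then
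\[
\Delta(u\cdot\tilde n)=\pa_j\bigl(\omega_{ji}\tilde n_i+2u^i\pa_j\tilde n_i\bigr)-\omega_{ji}\pa_j\tilde n_i,\qquad u\cdot\tilde n|_\Ga=U.
\]
By the $C^{1,\al}$ estimate for the Dirichlet problem \cite[Theorem~8.33]{GT}, the norm $\nn{u\cdot\tilde n}_{C^{1,\al}}$ is bounded by a multiple of
\[
I=\nn\omega_{C^\al}+\nn u_{C^\al}+\nn U_{C^{1,\al}}.
\]
Next, $u^i$ solves $\pa_j(\pa_ju^i-\omega_{ji})=0$ with the conormal data
\[
n_j(\pa_ju^i-\omega_{ji})=\pa_i(u\cdot\tilde n)-u^j\pa_i\tilde n_j,
\]
which are bounded in $C^\al$ by $CI$. The $C^{1,\al}$ estimate for the conormal problem \cite[Chapter~5]{Lie} gives $\nn u_{C^{1,\al}}\le CI$. We interpolate $\nn u_{C^\al}$ between $C^{1,\al}$ and $L^2$ and use $H^{2+\al}(\Ga_*)\subset C^{1,\al}$, obtaining \eqref{dc}.

(ii) Since $u$ is Lipschitz, $\eta(t)$ and its inverse have Lipschitz constants at most $e^{Ct}$. From $\pa_t\nabla\eta=(\nabla u\circ\eta)\nabla\eta$, we then get $\nn{\nabla\eta-I}_{C^\al}\les t$. The Cauchy invariance, in the form
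\[
\omega(t)\circ\eta(t)=\nabla\eta(t)\,\omega(0),
\]
and the bound $\nn w_{L^2}\les1$ imply \eqref{om}. On $\Ga_*$, we have $\pa_t\dot\zeta=(w-W\cdot\nabla_*v)\cdot\nu+v\cdot\pa_t\nu$, which is bounded in $L^2$ by \eqref{plow}. Since also $\nn{\dot\zeta}_{H^1}\les1$, we obtain \eqref{st}.
\end{proof}

\section{The concluding estimates}

In this section, the constants depend only on $R$, $\al$, $\delta$, and $\Om_*$.

\begin{proof}[Proof of Theorem~\ref{T1}]
{\bf Regularization of the data.} The surface and the flux are smoothed at the frequency $2^k$. The remaining, rough, part of the velocity is smoothed at a much finer scale, so that it does not spoil the rate of convergence. Let
\[
V=(\det\nabla\Phi)(\nabla\Phi)^{-1}(u_0\circ\Phi)
\]
be the Piola transform of $u_0$, where $\Phi$ corresponds to $\zeta_0$. Then $V$ is divergence-free and bounded in $C^{1,\al}(\overline{\Om_*})$. Its flux $\lambda=V\cdot n_*=J\dot\zeta_0$ has mean zero and is bounded in $H^{2+\delta}$. Let $\mathcal G\lambda$ be the gradient of a harmonic function in $\Om_*$ with the normal derivative $\lambda$. We have $\mathcal G\colon H^r(\Ga_*)\to H^{r+0.5}(\Om_*)$ for $r\ge-0.5$, and $H^{2.5+\delta}(\Om_*)\subset C^{1,\al}$. Hence $V^{\rm t}=V-\mathcal G\lambda$ is divergence-free, tangent to $\Ga_*$, and bounded in $C^{1,\al}$.

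We extend $V^{\rm t}$, mollify it at a sufficiently fine scale, and apply the Leray projector of $\Om_*$, which is bounded on $L^2$ and on $C^{1,\al}$. This produces smooth divergence-free fields $V_k^{\rm t}$, tangent to $\Ga_*$, with
\[
\nn{V_k^{\rm t}}_{C^{1,\al}}\les1,\qquad\nn{V_k^{\rm t}-V^{\rm t}}_{L^2}\le2^{-4k}.
\]
Let $Q_{\le k}$ be the spectral projection of $(-\Delta_{\Ga_*})^{1/2}$ to $[0,2^k]$. Put $Q_k=Q_{\le k}-Q_{\le k-1}$ for $k\ge1$, and $Q_0=Q_{\le0}$. There is $k_0\les1$ such that $\nn{Q_{\le k}\zeta_0}_{C^{1,1/2}}\le3\rho/2$ for $k\ge k_0$. For such $k$, define smooth states by
\[
\zeta_k(0)=Q_{\le k}\zeta_0,\qquad v_k(0)=(\det\nabla\Phi_k)^{-1}\nabla\Phi_k\bigl(V_k^{\rm t}+\mathcal GQ_{\le k}\lambda\bigr),
\]
where $\Phi_k$ and $J_k$ correspond to $\zeta_k(0)$. Then $\dot\zeta_k(0)=J_k^{-1}Q_{\le k}\lambda$, and the control norms of these states are bounded uniformly in $k$. Also, $\zeta_k(0)\to\zeta_0$ in $H^{3.5+\delta}$ and $v_k(0)\to u_0\circ\Phi$ in $L^2$.

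With $\gamma=(0.5-\delta)/2$, introduce the frequency envelope
\[
c_k=2^{-\gamma k}+\sum_{l\ge0}2^{-\gamma|k-l|}\bigl(\nn{Q_l\zeta_0}_{H^{3.5+\delta}}+\nn{Q_l\lambda}_{H^{2+\delta}}\bigr).
\]
It satisfies $\sum_kc_k^2\les1$, and $c_{k+1}$ is comparable to $c_k$. We have $\nn{\nabla\Phi_{k+1}-\nabla\Phi_k}_{L^2}\les\nn{Q_{k+1}\zeta_0}_{H^1}$ and $\nn{\mathcal GQ_{k+1}\lambda}_{L^2}\les\nn{Q_{k+1}\lambda}_{H^{-0.5}}$. Therefore,
\begin{equation}\label{init}
\begin{split}
&E_k(0)\les2^{(0.5-\delta)k}c_k,\\
&\nn{\zeta_{k+1}(0)-\zeta_k(0)}_{H^1}+\nn{v_{k+1}(0)-v_k(0)}_{L^2}\les2^{-(2.5+\delta)k}c_k.
\end{split}
\end{equation}

{\bf A common time of existence.} Let $(\zeta_k,u_k)$ be the solutions given by Theorem~\ref{T3}, and set
\[
\Lambda_k=\nn{\sv_k}_{\XX^{2+\al}}+\nn{\omega_k}_{C^\al}+\nn{u_k}_{L^2}.
\]
This is a continuous function of time. Choose $M_0\ge1$, with $M_0\les1$, so that $\Lambda_k(0)\le M_0$ for all $k\ge k_0$. Fix $K>k_0$. Let $T_K\in(0,1]$ be the supremum of the times up to which all the solutions with $k_0\le k\le K$ exist and satisfy
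\begin{equation}\label{boot}
\Lambda_k\le2M_0,\qquad\nn{\zeta_k}_{C^{1,1/2}}\le2\rho.
\end{equation}
By \eqref{dc}, their control norms on $[0,T_K)$ are bounded by a number $M$ which depends only on $M_0$. Lemma~\ref{Len}, Theorem~\ref{T2}, and \eqref{init} then give, on this interval,
\begin{align}
&\nn{\sv_k}_{\XX^{2.5}}\les2^{(0.5-\delta)k}c_k,\qquad k_0\le k\le K,\label{hi}\\
&\nn{\sv_{k+1}-\sv_k}_{\XX^{-0.5}}+\nn{v_{k+1}-v_k}_{L^2}\les2^{-(2.5+\delta)k}c_k,\qquad k_0\le k<K.\label{lo}
\end{align}
The bounds \eqref{boot} and \eqref{hi}, together with $\MM\le M$, exclude all the alternatives in Theorem~\ref{T3}. Thus each of these solutions extends beyond $T_K$.

By \eqref{hi} and \eqref{lo},
\[
\nn{Q_l(\sv_{k+1}-\sv_k)}_{\XX^{2+\delta}}\les c_k\min\bigl\{2^{(0.5-\delta)(k-l)},2^{(2.5+\delta)(l-k)}\bigr\}.
\]
We sum in $k$ and take the $\ell^2$ norm in $l$. Young's inequality gives
\begin{equation}\label{tail}
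\nn{\sv_{k'}-\sv_k}_{\XX^{2+\delta}}^2\les\sum_{i\ge k}c_i^2,\qquad k_0\le k\le k'\le K.
\end{equation}
Together with \eqref{hi} for $k=k_0$, this shows that $\nn{\sv_k}_{\XX^{2+\delta}}\les1$, uniformly in $k$ and $K$. Since $\al<\delta$, we may interpolate this bound with \eqref{st} and obtain
\[
\nn{\sv_k(t)-\sv_k(0)}_{\XX^{2+\al}}\les t^{\theta},\qquad\theta=\frac{\delta-\al}{2.5+\delta}.
\]
With \eqref{om}, we arrive at
\[
\Lambda_k(t)\le M_0+Ct^\theta,\qquad\nn{\zeta_k(t)}_{C^{1,1/2}}\le\frac{3\rho}2+Ct^\theta,
\]
where $C$ is independent of $K$. Choose $T\in(0,1)$ so that $CT^\theta<\min\{M_0,\rho/2\}$. If $T_K\le T$, then both inequalities in \eqref{boot} are strict at $T_K$, which contradicts the definition of $T_K$. Hence $T_K>T$ for all $K$, and \eqref{boot}--\eqref{tail} hold on $[0,T]$ for all $k\ge k_0$.

{\bf Passage to the limit.} By \eqref{tail}, $\sv_k$ converges in $C([0,T];\XX^{2+\delta})$ to some $\sv=(\zeta,\pa_t\zeta)$. By \eqref{lo}, $v_k$ converges in $C([0,T];L^2)$ to some $v$. Since $v_k$ is bounded in $C^{1,\al}$, it also converges in $C([0,T];C^{1,\beta})$ for $\beta<\al$, and the limit satisfies \eqref{bound}. In $\Om_*$, the equation \eqref{E1} reads
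\[
\pa_tv_k+\bigl((\nabla\Phi_k)^{-1}(v_k-\pa_t\Phi_k)\bigr)\cdot\nabla v_k+(\nabla\Phi_k)^{-T}\nabla(p_k\circ\Phi_k)=0.
\]
The functions $\nabla\Phi_k$, $\pa_t\Phi_k$, $v_k$, $\nabla v_k$, $\nu_k$, and $\kappa_k$ converge uniformly. By \eqref{plow}, $p_k\circ\Phi_k$ is bounded in $L^\infty_tH^2$, and hence $\pa_tv_k$ is bounded in $L^\infty_tL^2$. Taking a weak-$*$ limit of the pressures, we conclude that $(\zeta,v\circ\Phi^{-1})$ is a solution with the data $(\zeta_0,u_0)$. It is unique by Theorem~\ref{T2}.

{\bf Continuous dependence.} Consider a convergent sequence of data as in the statement, indexed by a superscript $i$. By Theorem~\ref{T2}, $(\sv^i,v^i)$ converges in $C([0,T];\XX^{-0.5}\times L^2)$. By \eqref{bound}, $v^i$ then converges in $C([0,T];C^{1,\beta})$. The envelopes $c^i$ converge in $\ell^2$, so their tails are uniformly small. By \eqref{tail}, $\sv_k^i\to\sv^i$ in $\XX^{2+\delta}$ as $k\to\infty$, uniformly in $i$ and $t$. For a fixed $k$, the functions $\sv_k^i(t)$ are bounded in $\XX^{2.5}$ by \eqref{hi}. Therefore, all the values $\sv^i(t)$ lie in a compact subset of $\XX^{2+\delta}$. On this set, the norms of $\XX^{2+\delta}$ and $\XX^{-0.5}$ define the same uniform structure. Hence $\sv^i$ converges in $C([0,T];\XX^{2+\delta})$, and the proof is complete.
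\end{proof}

\end{document}
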